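\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{leftmargin=*,label=(\roman*),align=left}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\Rtil}{\widetilde{\R}}
\newcommand{\Gb}{\mathcal G_b}
\newcommand{\GD}{\mathcal{GD}}
\newcommand{\Sch}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
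\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Well-posedness of the cubic Schr\"odinger equation]
{Unconditional well-posedness of the defocusing cubic Schr\"odinger
equation for generalized functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing cubic Schr\"odinger equation on the line is
globally well posed in the sharp topology for all Colombeau generalized
functions with moderate sup-norms, in particular for all compactly supported
generalized smooth functions. No logarithmic growth condition is imposed. For
the focusing equation uniqueness fails. The result rests on two theorems about
classical solutions. Every smooth datum with bounded derivatives has a global
solution, which grows at most polynomially in time. This solution depends
H\"older continuously on the datum, with a constant that is polynomial, instead
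of exponential, in the time and in the size of the datum. The stability
estimate comes from reading iterated B\"acklund transformations as an
interpolation problem for generalized analytic functions on a cylinder.
\end{abstract}

\maketitle

\section{Introduction}

Colombeau algebras were built in order to pose nonlinear differential equations
with singular data, and the sharp topology is the setting in which such
problems are expected to be well posed. In \cite{GK}, Giordano and Kunzinger
described this topology on the spaces $\GD_K$ of compactly supported
generalized smooth functions (GSF) by means of norms $\|\cdot\|_m$ with values
in the ring $\Rtil$ of generalized numbers. They asked whether these norms allow
classical results, such as the Picard--Lindel\"of theorem, to be carried over to
generalized functions.

For nonlinear evolution equations on non-infinitesimal time intervals the
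obstacle is the exponential function. Consider the defocusing cubic
Schr\"odinger equation
\begin{equation}\label{eq:NLS}
 i\partial_tu=-\partial_x^2u+2|u|^2u,\qquad (t,x)\in\R^2 .
\end{equation}
A generalized solution is represented by functions of size $\eps^{-N}$ which
satisfy the equation up to errors smaller than every power of $\eps$.
Gronwall's inequality multiplies these errors by $\exp(Ct\eps^{-2N})$, and so
says nothing about uniqueness. The uniqueness results for dispersive equations
that we know of go through this inequality and therefore need logarithmic
bounds (cf., e.g., \cite{BO,Ob,Bu,Me}). Such bounds already fail for the
standard embedding of the Dirac delta.

We show that for \eqref{eq:NLS} no such condition is needed. Every generalized
datum with moderate sup-norms has exactly one solution, for all finite and
infinite times $t\in\Rtil$, and
\begin{equation}\label{eq:main}
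 \|u(t)-v(t)\|_m\le C\bigl((1+|t|)(1+\|u_0\|_K+\|v_0\|_K)\bigr)^N\,
 \|u_0-v_0\|_0^{\alpha}
\end{equation}
in the generalized norms (Thm.~\ref{thm:sharp}). Here $\alpha>0$ is an absolute
constant and $C,K,N$ depend only on $m$. The sign of the nonlinearity matters:
in the focusing case even a constant datum can have two solutions
(Ex.~\ref{exa:focusing}).

The proof requires two facts about classical solutions, both of which appear to
be new. The first is that \eqref{eq:NLS} has a global solution for \emph{every}
smooth datum with bounded derivatives (Thm.~\ref{thm:global}). Global existence
has been known under structural assumptions, for instance for data with square
integrable derivative \cite{Zh}, for a class of limit periodic data \cite{Oh},
and for localized perturbations of periodic data \cite{KK}. The problem for
general bounded data is discussed in \cite{DSS}; for the Korteweg--de Vries
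equation see \cite{Ko}. The second fact is that \eqref{eq:main} holds for these
classical solutions (Thm.~\ref{thm:stability}). Thus a perturbation of size
$\delta$ stays small up to times that are a power of $1/\delta$, however large
the solution is. Gronwall's inequality reaches only times of order
$\log(1/\delta)$.

For global existence we use the method of commuting flows of Killip and
Vi\c san \cite{KV}, developed for \eqref{eq:NLS} in \cite{HKV}. We combine such
flows so that they approximate \eqref{eq:NLS} to arbitrarily high order while
propagating at finite speed. For stability we approximate \eqref{eq:NLS} by many
B\"acklund transformations, whose composition is given by a classical
determinant \cite{MS}. For the Korteweg--de Vries and Kadomtsev--Petviashvili
equations, tau functions are partition functions of nonintersecting paths
\cite{QR}. We do not use positivity of this kind. Instead we space the spectral
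parameters evenly on a vertical line. The determinant then belongs to an
interpolation problem for the equation $2\dbar W=Q\overline W$ on a cylinder, and
its variation is a difference of two Green functions whose zeros are known. The
similarity principle of Bers and Vekua \cite{Ve} bounds their logarithms
polynomially. The same $\dbar$-equation is the spectral problem of the
Davey--Stewartson II equation \cite{NRT}, and logarithms of zero-free solutions
are a familiar tool in the Calder\'on problem \cite{AP}.

The paper is organized as follows. After fixing notation, we collect in
Section~\ref{sec2} what we need from scattering theory. Section~\ref{sec3} shows
that the flow is local up to small errors and deduces global existence. The
central estimate on B\"acklund determinants is proved in Section~\ref{sec4} and
is turned into polynomial stability in Section~\ref{sec5}. In Section~\ref{sec6}
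we return to generalized functions.

\subsection{Basic notions}

All functions are complex valued, and $\Sch$ is the Schwartz space on $\R$. We
write $C_b^\infty$ for the smooth functions on $\R$ all of whose derivatives are
bounded, and $\|q\|_{C^m}:=\max_{j\le m}\sup|\partial^jq|$. We shall use the
Landau--Kolmogorov inequality
\begin{equation}\label{eq:LK}
 \|q\|_{C^m}\le C_m\|q\|_{C^0}^{1/2}\|q\|_{C^{2m}}^{1/2},
\end{equation}
which also holds on every interval of length at least $1$. A function of $(t,x)$
is called \emph{admissible} if it is smooth and each of its derivatives is
bounded whenever $t$ ranges over a compact interval.

A net $(a_\eps)_{\eps\in(0,1]}$ of numbers is moderate if $a_\eps=O(\eps^{-N})$
for some $N$, and negligible if $a_\eps=O(\eps^N)$ for all $N$. The ring $\Rtil$
consists of the moderate real nets modulo the negligible ones. Similarly,
$\Gb(\R)$ consists of the nets $(u_\eps)$ in $C_b^\infty$ all of whose $C^m$-norms
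are moderate, modulo those for which these norms are negligible (cf.\
\cite{BO}). The \emph{generalized norms}
\[
 \|u\|_m:=\bigl[\|u_\eps\|_{C^m}\bigr]\in\Rtil
\]
define the sharp topology on $\Gb(\R)$, through balls with positive invertible
radii. By \cite[Sec.~3 and 4]{GK}, the space $\GD(\Rtil,\Rtil^2)$ of compactly
supported GSF with values in $\Rtil^2\cong\widetilde\CC$ embeds into $\Gb(\R)$,
and the norms above are equivalent to those of \cite{GK}. The algebra $\Gb(\R)$
also contains the periodic Colombeau functions and, via convolution, all finite
sums of derivatives of bounded functions. In particular it contains $\delta$ and
its powers.

Let $T=[T_\eps]\in\Rtil$ be positive and invertible, with a fixed representative
$T_\eps>0$. The differential algebra $\Gb([-T,T]\times\R)$ is defined in the same
way from nets of admissible functions on $[-T_\eps,T_\eps]\times\R$, using the
sup-norms of all derivatives in $(t,x)$.

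\section{\label{sec2}Weyl functions and commuting transformations}

For $q\in\Sch$ consider the Zakharov--Shabat system
\begin{equation}\label{eq:ZS}
 \psi'=\begin{pmatrix}-ik&q\\ \bar q&ik\end{pmatrix}\psi .
\end{equation}
For real $k$, the solution that behaves like $(e^{-ikx},0)$ at $-\infty$ behaves
like $a(k)(e^{-ikx},r(k)e^{ikx})$ at $+\infty$. We say that $q,w\in\Sch$ are
\emph{isospectral} if their reflection coefficients $r$ have the same modulus.
We use the following classical facts \cite[Part I, Ch.~I--III]{FT}.

The map $q\mapsto r$ is a diffeomorphism of $\Sch$ onto
$\{r\in\Sch\mid\sup|r|<1\}$. Equation \eqref{eq:NLS} has a global flow $S_t$ on
$\Sch$, which multiplies $r$ by $e^{4ik^2t}$. Isospectral functions have the same
conserved quantities $I_j$, $j\in\N$. Here $I_0(q)=\int|q|^2$ and
$I_1(q)=\int|q'|^2+|q|^4$. In general $I_j(q)-\int|\partial^jq|^2$ is a linear
combination of integrals of monomials in $q,\bar q$ and their derivatives, each
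having $2l\ge4$ factors which carry $2(j+1-l)$ derivatives in total.

It will be important that the exponent $5/3$ in the next result is less than $2$.

\begin{lem}\label{lem:apriori}
For every $N$ there is $C_N\ge1$ with the following property. Let $R\ge1$,
$q\in\Sch$, $\|q\|_{H^{N+1}}\le R$ and $\mu:=C_NR^{5/3}$. Then every $w$
isospectral to $q$ satisfies
\begin{equation}\label{eq:mu}
 \|\partial^jw\|_{C^0}+\|\partial^jw\|_{L^2}\le\mu^{j+1}\qquad(0\le j\le N).
\end{equation}
\end{lem}

\begin{proof}
First, $\|w\|_{C^0}^3\le3\|w\|_{L^4}^2\|w'\|_{L^2}\le\frac32I_1(q)\le CR^4$. After
integration by parts, no factor of a monomial in $I_j$ carries more than half of
its derivatives. The inequalities of H\"older and Gagliardo--Nirenberg then give
\[
 \bigl|I_j(w)-\|\partial^jw\|_{L^2}^2\bigr|
 \le C\sum_{i<j}\|w\|_{C^0}^{2(j-i)}\|\partial^iw\|_{L^2}^2 .
\]
Applied to $q$, this yields $|I_j(q)|\le CR^{2j+2}$ for $j\le N+1$. Applied to $w$,
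it yields $\|\partial^jw\|_{L^2}\le CR^{1+4j/3}$ by induction on $j\le N+1$. Finally
$\|\partial^jw\|_{C^0}^2\le2\|\partial^jw\|_{L^2}\|\partial^{j+1}w\|_{L^2}
\le CR^{(10+8j)/3}$.
\end{proof}

Now let $b:=\im k>0$. Every solution of \eqref{eq:ZS} satisfies
\begin{equation}\label{eq:flux}
 (|\psi_1|^2-|\psi_2|^2)'=2b\,(|\psi_1|^2+|\psi_2|^2).
\end{equation}
The solutions decaying at $-\infty$ form a line, and by \eqref{eq:flux} the nonzero
ones have $|\psi_1|>|\psi_2|$. For them we set $\omega_-:=\psi_2/\psi_1$. For the
solutions decaying at $+\infty$ we set $\omega_+:=\psi_1/\psi_2$. These \emph{Weyl
functions} belong to $\Sch$, have modulus less than $1$, and satisfy
\begin{equation}\label{eq:Ric}
 \omega_-'=2ik\omega_-+\bar q-q\omega_-^2,\qquad
 \omega_+'=-2ik\omega_++q-\bar q\omega_+^2 .
\end{equation}
The equations \eqref{eq:Ric} have formal solutions
$\sum_{l\ge1}\omega_{\pm,l}k^{-l}$, whose coefficients are differential polynomials
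in $q,\bar q$. They begin with
\begin{equation}\label{eq:exp}
\begin{aligned}
 \omega_-&\sim\frac{i\bar q}{2k}+\frac{\bar q'}{4k^2}
   -\frac{i(\bar q''-|q|^2\bar q)}{8k^3}+\cdots,\\
 \omega_+&\sim-\frac{iq}{2k}+\frac{q'}{4k^2}+\frac{i(q''-|q|^2q)}{8k^3}+\cdots .
\end{aligned}
\end{equation}

\begin{lem}\label{lem:Weyl}
Let $w,\tilde w\in\Sch$ satisfy \eqref{eq:mu}, and let $\im k\ge\lambda$, where
$\lambda/\mu$ exceeds a sufficiently large constant depending on $N$. Then:
\begin{enumerate}
\item $|\omega_\pm|\le\mu/\lambda\le\frac12$;
\item $|\omega_{\pm,l}|\le C\mu^l$ for $l<N$, and
 $\bigl|\omega_\pm-\sum_{l<N}\omega_{\pm,l}k^{-l}\bigr|\le C(\mu/\lambda)^N$;
\item for $x_0\in\R$ and $\|f\|_{\lambda,x_0}:=\sup_xe^{-\lambda|x-x_0|/2}|f(x)|$, the
 Weyl functions of $w$ and $\tilde w$ satisfy
 $\|\omega_\pm-\tilde\omega_\pm\|_{\lambda,x_0}\le4\lambda^{-1}\|w-\tilde w\|_{\lambda,x_0}$.
\end{enumerate}
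\end{lem}

\begin{proof}
We treat $\omega_-$; the other case is symmetric. A bounded solution of
$e'=\gamma e+f$ with $\re\gamma\le-\lambda$ obeys
$|e(x)|\le\int_{-\infty}^xe^{-\lambda(x-y)}|f(y)|\dd y$. For (i), take $e=\omega_-$,
$\gamma=2ik-w\omega_-$ and $f=\bar w$. For (ii), note that $\omega_{-,l}$ has weight
$l$ if $w$, $\bar w$ and $\partial$ have weight $1$. Hence the truncated series
$\omega^\sharp$ solves \eqref{eq:Ric} up to an error $O(\mu^N\lambda^{1-N})$, and we
take $e=\omega_--\omega^\sharp$ and $\gamma=2ik-w(\omega_-+\omega^\sharp)$. For (iii),
take $e=\omega_--\tilde\omega_-$ and $\gamma=2ik-w(\omega_-+\tilde\omega_-)$; then
$|f|\le2|w-\tilde w|$.
\end{proof}

We need two kinds of transformations that commute with $S_t$. Let
$\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For finitely many
$k_j$ in the upper half-plane and $c_j\in\CC$, consider
\begin{equation}\label{eq:Gamma}
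 i\partial_tq=X(q):=\sum_j\Biggl(\frac{c_j\omega_+}{1-\omega_-\omega_+}
 -\overline{\Bigl(\frac{c_j\omega_-}{1-\omega_-\omega_+}\Bigr)}\Biggr)\Bigg|_{k=k_j}.
\end{equation}
This is the Hamiltonian equation generated by $-2\re\sum_jc_j\log a(k_j)$, which is
a function of the action variables. It therefore has a global smooth flow
$\Gamma_t$ on $\Sch$, which multiplies $r$ by a unimodular function independent of
$q$ (\cite[Part I, Ch.~III]{FT}; cf.\ \cite{HKV}). The multiplier can be read off
from the Lax pair. If $\Pi_j$ is the projection onto $(1,\omega_-)$ along
$(\omega_+,1)$ at $k=k_j$, then \eqref{eq:Gamma} is the compatibility condition of
\eqref{eq:ZS} with
\[
 \partial_t\psi=\frac12\sum_j\Bigl(\frac{c_j\Pi_j}{k-k_j}
 +\frac{\bar c_j\,\sigma_1\overline{\Pi}_j\sigma_1}{k-\bar k_j}\Bigr)\psi ,
\]
and this matrix has the same diagonal limit at $x=\pm\infty$.

Next, fix $k$ with $b=\im k>0$ and a solution $\psi\ne0$ decaying at $-\infty$. Set
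\begin{equation}\label{eq:Psi}
 \Psi:=\begin{pmatrix}\psi_1&\bar\psi_2\\ \psi_2&\bar\psi_1\end{pmatrix},\qquad
 \Lambda:=\diag(k,\bar k),\qquad D:=\Psi\Lambda\Psi^{-1}.
\end{equation}
Multiplication by $k'-D$ maps the solutions of \eqref{eq:ZS} with parameter $k'$ to
those for the new potential
\begin{equation}\label{eq:Back}
 B_kq:=q-2iD_{12}=q-\frac{4b\,\bar\omega_-}{1-|\omega_-|^2}\in\Sch ,
\end{equation}
the \emph{B\"acklund transform} of $q$ (\cite{MS}). Since $D\to\Lambda$ as
$x\to\pm\infty$, the map $B_k$ multiplies $r(\xi)$ by $(\xi-\bar k)/(\xi-k)$.

Consequently $S_t$, $\Gamma_t$, $B_k$, translations and multiplications by constant
phases all commute with each other, and each of them maps $q$ to an isospectral
function.

\section{\label{sec3}Locality and global existence for bounded data}

A bounded function cut off at distance $L$ has Sobolev norms of order $L^{1/2}$. By
Lemma~\ref{lem:apriori}, the resulting solution lives at frequencies of order at
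most $L^{5/6}$. So the cut-off should not be felt near the origin for a long time.
The flows $\Gamma_t$ allow us to make this precise.

\begin{prop}\label{prop:local}
For every $m$ there are $K$ and $L_0$ with the following property. Let $L\ge L_0$
and $|t|\le L^{1/20}$. Let $q,p\in\Sch$ have $H^K$-norms at most $L^{0.51}$ and
coincide on $[y-L,y+L]$. Then
\[
 |\partial^j(S_tq-S_tp)|\le L^{-1}\quad\text{on }[y-L/2,y+L/2]\qquad(j\le m).
\]
\end{prop}

\begin{proof}
Set $N:=40m+160$ and $K:=N+1$; constants may depend on $m$. By
Lemma~\ref{lem:apriori}, all functions isospectral to $q$ or to $p$ satisfy
\eqref{eq:mu} with $\mu=CL^{0.85}$. Put $\lambda:=L^{0.9}$ and $k_j:=ij\lambda$ for
$1\le j<N$. Solve the Vandermonde system
\[
 \sum_jc_jk_j^{-3}=4i,\qquad\sum_jc_jk_j^{-l}=0\quad(1\le l<N,\ l\ne3).
\]
Then $|c_j|\le C\lambda^3$. Let $\Gamma_t$ be the corresponding flow.

By \eqref{eq:exp}, the coefficients of $k^{-3}$ in the expansions of
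$\omega_+/(1-\omega_-\omega_+)$ and $\omega_-/(1-\omega_-\omega_+)$ are
$\frac i8(q''-2|q|^2q)$ and its complex conjugate, respectively. Hence
Lemma~\ref{lem:Weyl} gives
\[
 \bigl\|X(w)-(-w''+2|w|^2w)\bigr\|_{C^0}\le C\lambda^3(\mu/\lambda)^N
\]
for all $w$ isospectral to $q$ or to $p$. Since the flows commute,
$w_s:=S_{t-s}\Gamma_sq$ satisfies
$i\partial_sw_s=X(w_s)-(-w_s''+2|w_s|^2w_s)$. Integrating in $s$, we obtain
\[
 \|\Gamma_tq-S_tq\|_{C^0}\le C|t|\lambda^3(\mu/\lambda)^N\le CL^{-2m-5},
\]
and likewise for $p$.

Let $|x_0-y|\le L/2$. By Lemma~\ref{lem:Weyl} (i) and (iii), $X$ is
$C\lambda^2$-Lipschitz with respect to $\|\cdot\|_{\lambda,x_0}$ on the functions
satisfying \eqref{eq:mu}. Moreover $\|q-p\|_{\lambda,x_0}\le2\mu e^{-\lambda L/4}$.
Gronwall's inequality gives
\[
 |\Gamma_tq(x_0)-\Gamma_tp(x_0)|\le2\mu\exp\bigl(C\lambda^2|t|-\lambda L/4\bigr)
 \le e^{-L}
\]
for large $L$, because $\lambda|t|\le L^{0.95}$. Thus $|S_tq-S_tp|\le CL^{-2m-5}$ on
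$[y-L/2,y+L/2]$. The $C^{2m}$-norms of $S_tq$ and $S_tp$ are at most $L^{2m+1}$, so
\eqref{eq:LK} finishes the proof.
\end{proof}

For uniqueness we use the following standard short-time estimate.

\begin{lem}\label{lem:short}
Let $u,v$ be admissible on $[0,h]\times\R$, with $u(0)=v(0)$. Suppose that $u$
solves \eqref{eq:NLS}, and put $f:=i\partial_tv+\partial_x^2v-2|v|^2v$. If
$\|u(t)\|_{C^2},\|v(t)\|_{C^2}\le B$ for all $t$, where $B\ge1$ and $h\le B^{-2}$, then
$\sup_t\|u(t)-v(t)\|_{C^0}\le C\sup_t\|f(t)\|_{C^2}$.
\end{lem}

\begin{proof}
The modulation space $M^{\infty,1}(\R)$ is an algebra closed under conjugation, with
$\|g\|_{C^0}\le C\|g\|_{M^{\infty,1}}\le C'\|g\|_{C^2}$, and $e^{it\partial^2}$ is
uniformly bounded on it for $|t|\le1$ (see \cite{BeO}). Apply Duhamel's formula
and Gronwall's inequality in this space.
\end{proof}

Fix $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For
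$q\in C_b^\infty$ set $q^{L,y}:=\chi((\cdot-y)/L)\,q$.

\begin{thm}\label{thm:global}
For every $q\in C_b^\infty$, equation \eqref{eq:NLS} has exactly one admissible
solution on $\R^2$ with initial value $q$. We denote it again by $S_tq$. For every
$m$ there are $K$ and $C$ such that, with
$L_*:=C\bigl((1+|t|)(1+\|q\|_{C^K})\bigr)^{100}$,
\begin{gather}
 \|S_tq\|_{C^m}\le2L_*^{m+1},\label{eq:growth}\\
 |\partial^jS_tq(y)-\partial^jS_tq^{L,y}(y)|\le2/L
 \qquad(y\in\R,\ L\ge L_*,\ j\le m).\label{eq:cut}
\end{gather}
\end{thm}

\begin{proof}
Take $K$ from Prop.~\ref{prop:local}. We have
$\|q^{L,y}\|_{H^K}\le C\|q\|_{C^K}L^{1/2}$. So, if the constant in $L_*$ is large and
$L_*\le L\le L'\le2L$, then Prop.~\ref{prop:local} applies to $q^{L,y}$ and
$q^{L',y}$. Summing over dyadic scales, we see that $S_tq^{L,y}$ converges as
$L\to\infty$, with $m$ derivatives in $x$ and locally uniformly in $(t,x)$. At the
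point $y$, the limit and its first $m$ derivatives differ from those of
$S_tq^{L,y}$ by at most $2/L$.

For two centers $y,y'$ and large $L$, the functions $q^{L,y}$ and $q^{L,y'}$ coincide
on $[y-L/2,y+L/2]$. By Prop.~\ref{prop:local} the limit therefore does not depend on
the center. Since $m$ is arbitrary, it is a smooth solution of \eqref{eq:NLS}, and
it satisfies \eqref{eq:cut}. Lemma~\ref{lem:apriori} gives
$\|S_tq^{L_*,y}\|_{C^m}\le L_*^{m+1}$, whence \eqref{eq:growth}. Time derivatives are
bounded by means of the equation. Uniqueness follows from Lemma~\ref{lem:short}
and the symmetry $u(t)\mapsto\bar u(-t)$.
\end{proof}

\section{\label{sec4}B\"acklund determinants and generalized analytic functions}

The flows $\Gamma_t$ do not help with stability, since the Lipschitz bound that we
used for them is of size $\exp(C\lambda^2|t|)$. In this section we show that certain
long products of B\"acklund transformations behave much better.

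Let $q\in C_c^\infty(\R)$, and let $k_1,\dots,k_n$ be distinct points of the upper
half-plane. Let $\psi^j$ be the solution of \eqref{eq:ZS} with $k=k_j$ that decays at
$-\infty$, normalized by $\psi^j_1=e^{-ik_jx}$ to the right of $\supp q$. With
$\Psi_j$ and $\Lambda_j$ as in \eqref{eq:Psi}, define the $2n\times2n$ determinant
\[
 \tau_q(x):=\det\bigl(\Psi_j(x)\Lambda_j^{\,l}\bigr)_{0\le l<n,\ 1\le j\le n}.
\]

\begin{lem}\label{lem:det}
We have $\tau_q>0$ and
$|B_{k_n}\cdots B_{k_1}q|^2=|q|^2-(\log\tau_q)''$.
\end{lem}

\begin{proof}
We prove this for $q\in\Sch$ and an arbitrary normalization of the $\psi^j$. Let
$n=1$. Then $\tau_q=|\psi_1|^2-|\psi_2|^2>0$, and \eqref{eq:flux} gives
$(\log\tau_q)'=2b+4b|\omega_-|^2/(1-|\omega_-|^2)$. By \eqref{eq:Ric},
$(|\omega_-|^2)'=-4b|\omega_-|^2+2(1-|\omega_-|^2)\re(q\omega_-)$. Therefore
\[
 (\log\tau_q)''=\frac{8b\re(q\omega_-)}{1-|\omega_-|^2}
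 -\frac{16b^2|\omega_-|^2}{(1-|\omega_-|^2)^2}=|q|^2-|B_kq|^2 .
\]

For $n>1$ let $D:=\Psi_1\Lambda_1\Psi_1^{-1}$. For $l=n-1,\dots,1$, subtract $D$ times
the block row $l-1$ from the block row $l$. The blocks in row $l$ become
$(\Psi_j\Lambda_j-D\Psi_j)\Lambda_j^{l-1}$, which vanish for $j=1$. For $j>1$, the
matrix $\Psi_j\Lambda_j-D\Psi_j$ is the matrix \eqref{eq:Psi} formed from
$(k_j-D)\psi^j$, because $\sigma_1\overline D\sigma_1=D$. This is a nonzero solution for
the potential $B_{k_1}q$ which decays at $-\infty$. So $\tau_q$ is $\det\Psi_1$ times a
determinant of the same kind for $B_{k_1}q$, and the claim follows by induction.
\end{proof}

From now on in this section the parameters are $k_j=ij$ with $n<j\le2n$, and the
potential is called $Q$. Write $\|Q\|_*:=\|Q\|_{L^1}+\|Q\|_{C^0}$. On the cylinder
$\CC/2\pi i\mathbb Z$, with coordinate $\zeta=y+is$, consider the real-linear equation
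\begin{equation}\label{eq:Vekua}
 2\dbar W=Q(y)\overline W,\qquad 2\dbar=\partial_y+i\partial_s .
\end{equation}
It is elliptic, so its distributional solutions are smooth. The Cauchy kernel of
the cylinder is $\kappa(\zeta):=(1-e^{-\zeta})^{-1}$. Thus
$\mathcal Cf:=\pi^{-1}\kappa*f$ satisfies $\dbar\,\mathcal Cf=f$. We call $\sigma$ an
\emph{exponent at $\zeta_0$} if $\sigma=\mathcal Cf-\mathcal Cf(\zeta_0)$ for a
measurable $f$ with $|f(y+is)|\le|Q(y)|$. Away from $0$ the kernel $\kappa$ and its
derivative are bounded, and near $0$ it is $1/\zeta$ plus a holomorphic function.
Hence every exponent satisfies
\begin{equation}\label{eq:Holder}
 |\sigma|\le C\|Q\|_*,\qquad
 |\sigma(\zeta)-\sigma(\zeta')|\le C\|Q\|_*|\zeta-\zeta'|^{1/2}.
\end{equation}
The next lemma is the similarity principle (cf.\ \cite[Ch.~III]{Ve}).

\begin{lem}\label{lem:sim}
Let $Q\in C_c^\infty(\R)$, and let $\zeta_0$ be a point of the cylinder.
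\begin{enumerate}
\item Every solution of \eqref{eq:Vekua} on the cylinder has the form $ge^\sigma$,
 with $g$ holomorphic and $\sigma$ an exponent at $\zeta_0$.
\item For every meromorphic $g$ on the cylinder there is an exponent $\sigma$ at
 $\zeta_0$ such that $ge^\sigma$ solves \eqref{eq:Vekua} away from the poles of $g$.
\item A solution on the cylinder which is $O(e^{(n+1)y})$ as $y\to-\infty$ and
 $O(e^{ny})$ as $y\to+\infty$ vanishes identically.
\end{enumerate}
\end{lem}

\begin{proof}
(i): Take $f=Q\overline W/(2W)$ where $W\ne0$, and $f=0$ elsewhere. Then
$\dbar(e^{-\sigma}W)=0$.

(ii): Assume $g\not\equiv0$. To a continuous function $\sigma$ on the compact set
$\{y\in\supp Q\}$ assign the exponent defined by
$f=\frac12Q\,(\bar g/g)\,e^{\bar\sigma-\sigma}$. This map is continuous in the uniform
norm, and by \eqref{eq:Holder} its range is relatively compact. Schauder's theorem
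provides a fixed point.

(iii): The function $g$ in (i) obeys the same bounds, so all coefficients of its
Laurent series in $e^\zeta$ vanish.
\end{proof}

We can now prove the estimate on which stability rests.

\begin{prop}\label{prop:key}
Let $k_j=ij$ for $n<j\le2n$. If $Q_0,Q_1\in C_c^\infty(\R)$ satisfy
$\|Q_0\|_*,\|Q_1\|_*\le M$ with $M\ge1$, then
\[
 \sup_{x\in\R}|\log\tau_{Q_0}(x)-\log\tau_{Q_1}(x)|\le C(M^2+n)\|Q_0-Q_1\|_* ,
\]
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
Fix $x$, viewed also as the point $x+i0$ of the cylinder. Let
$Q,U\in C_c^\infty(\R)$, where $\|Q\|_*\le3M$ and $U$ vanishes near $x$. It suffices to
prove that
\begin{equation}\label{eq:derbound}
 \Bigl|\frac{\mathrm d}{\mathrm dh}\Big|_{h=0}\log\tau_{Q+hU}(x)\Bigr|
 \le C(M^2+n)\|U\|_* .
\end{equation}
Indeed, we may then integrate \eqref{eq:derbound} along a segment, with $U$ equal to
$Q_1-Q_0$ cut off near $x$. The cut-off can be removed because $\tau_Q(x)$ is
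$L^1$-continuous in $Q$ for potentials supported in a fixed interval.

\emph{Step 1: $\tau_Q$ is an interpolation determinant.} For $c=(c_j)\in\CC^n$ set
\[
 W_c(y+is):=\sum_{j=n+1}^{2n}\Bigl(c_j\psi^j_1(y)e^{ijs}
 +\overline{c_j\psi^j_2(y)}\,e^{-ijs}\Bigr).
\]
By \eqref{eq:ZS} with $k=ij$, the function $W_c$ solves \eqref{eq:Vekua}. To the left
of $\supp Q$ it is a combination of the $e^{j\zeta}$, $n<j\le2n$. To the right it is
$\sum c_je^{j\zeta}$ plus a combination of the $e^{-j\zeta}$.

Let $V$ be the real vector space of all solutions on the cylinder that are
$O(e^{(n+1)y})$ as $y\to-\infty$ and $O(e^{2ny})$ as $y\to+\infty$. To the right of
$\supp Q$, an element of $V$ is a Laurent series in $e^\zeta$. Subtracting the $W_c$
with the same coefficients of order $n+1,\dots,2n$ leaves $0$, by
Lemma~\ref{lem:sim} (iii). Hence $c\mapsto W_c$ is an isomorphism of $\CC^n$ onto $V$.

Let $JW:=(\partial_s^lW(x))_{0\le l<n}$. Then $JW_c=A_1c+\overline{A_2c}$, where
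$(A_\nu)_{lj}=(ij)^l\psi^j_\nu(x)$. The real determinant of this map is
\[
 \det\begin{pmatrix}A_1&\overline{A_2}\\ A_2&\overline{A_1}\end{pmatrix}=\tau_Q(x).
\]
In particular $J\colon V\to\CC^n$ is bijective, by Lemma~\ref{lem:det}.

\emph{Step 2: the variation.} For a point $\zeta_0$ put
$g(\zeta):=e^{n(\zeta-\zeta_0)}\kappa(\zeta-\zeta_0)$. For $z\in\CC$,
Lemma~\ref{lem:sim} (ii) provides a function $E_{\zeta_0}z=zge^\sigma$, with $\sigma$ an
exponent at $\zeta_0$, such that
\begin{equation}\label{eq:Green}
 \dbar(E_{\zeta_0}z)=\tfrac12Q\,\overline{E_{\zeta_0}z}+\pi z\,\delta_{\zeta_0}.
\end{equation}
It satisfies the bounds in Lemma~\ref{lem:sim} (iii), and is therefore the only
solution of \eqref{eq:Green} that does so. Consequently it is real-linear in $z$. By
uniqueness and the compactness coming from \eqref{eq:Holder}, it depends
continuously on $\zeta_0$, with values in $L^1_{\mathrm{loc}}$.

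Let $\dot W_c$ be the derivative at $h=0$ of the function $W_c$ for the potential
$Q+hU$. It solves $2\dbar\dot W_c=Q\overline{\dot W_c}+U\overline{W_c}$. By our
normalization it also satisfies the bounds in Lemma~\ref{lem:sim} (iii). Hence
\[
 \dot W_c=\frac1{2\pi}\int E_{\zeta_0}\bigl(U(\zeta_0)\overline{W_c(\zeta_0)}\bigr)
 \dd A(\zeta_0),
\]
where $\mathrm dA$ is the area measure. Since $U$ vanishes near $x$, interior elliptic
estimates allow us to apply $J$ under the integral. Let $H_{\zeta_0}z\in V$ be the
element with $JH_{\zeta_0}z=JE_{\zeta_0}z$. Jacobi's formula and the cyclicity of the
trace give
\begin{equation}\label{eq:trace}
\begin{aligned}
 \frac{\mathrm d}{\mathrm dh}\Big|_{h=0}\log\tau_{Q+hU}(x)
 &=\frac1{2\pi}\int\tr\Bigl(V\ni W\mapsto
   H_{\zeta_0}\bigl(U(\zeta_0)\overline{W(\zeta_0)}\bigr)\Bigr)\dd A(\zeta_0)\\
 &=\frac1{2\pi}\int\tr\Bigl(\CC\ni z\mapsto
   U(\zeta_0)\overline{(H_{\zeta_0}z)(\zeta_0)}\Bigr)\dd A(\zeta_0),
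\end{aligned}
\end{equation}
where the traces are taken over $\R$.

\emph{Step 3: the interpolant on the diagonal.} For $\zeta_0\ne x$ put
\[
 g_*(\zeta):=g(\zeta)\Bigl(\frac{e^\zeta-e^x}{e^{\zeta_0}-e^x}\Bigr)^n .
\]
Lemma~\ref{lem:sim} (ii) gives a second solution $zg_*e^{\sigma_*}$ of
\eqref{eq:Green}, with $\sigma_*$ an exponent at $\zeta_0$. It is smooth near $x$ and
is $O(|\zeta-x|^n)$ there, so $J$ annihilates it. It is $O(e^{(n+1)y})$ as
$y\to-\infty$ and $O(e^{2ny})$ as $y\to+\infty$. The difference of the two solutions
of \eqref{eq:Green} thus lies in $V$, and
\begin{equation}\label{eq:H}
 H_{\zeta_0}z=z\,(ge^{\sigma}-g_*e^{\sigma_*}).
\end{equation}

Let $\rho:=c_0\bigl(M^2+n+n|\kappa(\zeta_0-x)|\bigr)^{-1}$, with a small absolute
constant $c_0$. By \eqref{eq:Holder}, every exponent at $\zeta_0$ has modulus at most
$1$ on the disc $|\zeta-\zeta_0|\le\rho$. On the same disc,
\[
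 \Bigl|\frac{e^\zeta-e^x}{e^{\zeta_0}-e^x}-1\Bigr|
 =|e^{\zeta-\zeta_0}-1|\,|\kappa(\zeta_0-x)|\le\frac1n .
\]
So $|g|,|g_*|\le C/\rho$ on the boundary circle, and there
$|H_{\zeta_0}z|\le C|z|/\rho$ by \eqref{eq:H}. Now apply Lemma~\ref{lem:sim} (i) to
$H_{\zeta_0}z$, and the maximum principle to its holomorphic factor. We obtain
\[
 |(H_{\zeta_0}z)(\zeta_0)|\le C\bigl(M^2+n+n|\kappa(\zeta_0-x)|\bigr)|z| .
\]
The kernel $\kappa$ is integrable near $0$ and bounded elsewhere. Hence
$\int|U(\zeta_0)|\bigl(1+|\kappa(\zeta_0-x)|\bigr)\dd A(\zeta_0)\le C\|U\|_*$, and
\eqref{eq:derbound} follows from \eqref{eq:trace}.
\end{proof}

\section{\label{sec5}Polynomial stability}

To use Prop.~\ref{prop:key}, we must approximate $S_t$ by B\"acklund transformations
whose parameters lie on one vertical line. For $k=-\lambda+ib$ with
$\lambda\le b\le2\lambda$, set
\[
 d:=\frac b{|k|^2},\qquad\theta_k:=\frac{\lambda b}{2|k|^4},\qquad
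 G_kw:=\frac{\bar k}{k}\,(B_kw)(\cdot+d).
\]

\begin{lem}\label{lem:step}
Suppose that $w\in\Sch$ and all functions isospectral to it satisfy \eqref{eq:mu}
with $N=4$, and that $\lambda\ge C_0\mu$ for a large absolute constant $C_0$. Then
$\|G_kw-S_{\theta_k}w\|_{C^0}\le C\mu^4\lambda^{-3}$.
\end{lem}

\begin{proof}
All equalities in this proof hold up to errors $O(\mu^4\lambda^{-3})$ in $C^0$.
Inserting \eqref{eq:exp} into \eqref{eq:Back} and using Lemma~\ref{lem:Weyl} (ii), we
find
\begin{align*}
 \frac{\bar k}kB_kw
 &=w-dw'-\frac{id}{2\bar k}w''+\frac{id}2\Bigl(\frac1k+\frac1{\bar k}\Bigr)|w|^2w\\
 &=w-dw'+\frac{d^2}2w''+i\theta_k(w''-2|w|^2w).
\end{align*}
Since $d\le\lambda^{-1}$ and $\theta_k\le\lambda^{-2}$, Taylor's formula in $x$ gives
$G_kw=w+i\theta_k(w''-2|w|^2w)$. Taylor's formula in $t$ gives the same expression for
$S_{\theta_k}w$, because $|\partial_t^2S_tw|\le C\mu^5$.
\end{proof}

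\begin{prop}\label{prop:compact}
There are absolute constants $C$ and $N_0$ with the following property. Let $R\ge1$
and $|t|\le R$. Let $q,p\in C_c^\infty(\R)$ be supported in an interval of length $R$
and have $H^5$-norms at most $R$. Then
\[
 \|S_tq-S_tp\|_{C^0}\le CR^{N_0}\|q-p\|_{C^0}^{1/12}.
\]
\end{prop}

\begin{proof}
We write $\lesssim$ for an inequality that holds up to a factor $CR^N$ with absolute
constants $C$ and $N$. Let $\delta:=\|q-p\|_{C^0}>0$, and let $\mu\lesssim1$ be given by
Lemma~\ref{lem:apriori} with $N=4$. By symmetry we may assume $t>0$. Put
$\lambda:=\delta^{-1/6}$. If $\lambda<C_0\mu$, then $1\lesssim\delta^{1/12}$ and the claim
follows from \eqref{eq:mu}. So let $\lambda\ge C_0\mu$, and set
\[
 n:=\lceil40t\lambda^2/3\rceil,\qquad\beta:=\lambda/n,\qquad
 k_j:=-\lambda+ij\beta\quad(n<j\le2n).
\]
Then $n\lesssim\lambda^2$ and $\beta^{-1}\lesssim\lambda$.

\emph{Approximation.} Since $\int_1^2u(1+u^2)^{-2}\dd u=3/20$, we have
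\[
 t':=\sum_j\theta_{k_j}=\frac1{2\lambda^2}\sum_j\frac{j/n}{(1+(j/n)^2)^2}
 =t+O(\lambda^{-2}).
\]
Let $G:=G_{k_{2n}}\cdots G_{k_{n+1}}$. All the maps involved commute, so
\[
 Gq-S_{t'}q=\sum_j\bigl(G_{k_j}w_j-S_{\theta_{k_j}}w_j\bigr),\qquad
 w_j:=\Bigl(\prod_{l>j}S_{\theta_{k_l}}\Bigr)\Bigl(\prod_{l<j}G_{k_l}\Bigr)q .
\]
Each $w_j$ is isospectral to $q$. By Lemma~\ref{lem:step},
\begin{equation}\label{eq:approx}
 \|Gq-S_tq\|_{C^0}\lesssim n\lambda^{-3}+\lambda^{-2}\lesssim\lambda^{-1},
\end{equation}
and likewise for $p$.

\emph{Stability of the density.} Put $Q(y):=\beta^{-1}e^{-2i\lambda y/\beta}q(y/\beta)$.
If $\psi$ solves \eqref{eq:ZS} for $q$ and $k_j$, then
$(e^{-i\lambda x}\psi_1,e^{i\lambda x}\psi_2)$, as a function of $y=\beta x$, solves it
for $Q$ and $ij$, and the normalizations correspond. Since
$\Lambda_j=-\lambda+\beta\diag(ij,-ij)$, row operations give
$\tau_q(x)=\beta^{n(n-1)}\tau_Q(\beta x)$. Here $\tau_q$ is formed with the $k_j$, and
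$\tau_Q$ with the $ij$. Define $P$ from $p$ in the same way. Then
$\|Q\|_*,\|P\|_*\lesssim\lambda$ and $\|Q-P\|_*\lesssim\lambda\delta$. By
Prop.~\ref{prop:key},
\[
 \|\log\tau_q-\log\tau_p\|_{C^0}\lesssim\lambda^3\delta .
\]
By Lemma~\ref{lem:det}, the function $e:=|Gq|^2-|Gp|^2$ is a translate of
$|q|^2-|p|^2-(\log\tau_q-\log\tau_p)''$. By \eqref{eq:mu}, $\|e'\|_{C^0}\lesssim1$.
Comparing $e$ with its mollification at scale $\lambda^{-1}$, we get
$\|e\|_{C^0}\lesssim\lambda^{-1}+\delta+\lambda^5\delta\lesssim\delta^{1/6}$. Together
with \eqref{eq:approx}, this yields
\begin{equation}\label{eq:density}
 \bigl\||S_tq|^2-|S_tp|^2\bigr\|_{C^0}\lesssim\delta^{1/6}\qquad(0\le t\le R).
\end{equation}

\emph{Stability of the solution.} The functions $u=S_tq$ and $v=S_tp$ satisfy
\[
 i\partial_t(u-v)=(-\partial_x^2+2|u|^2)(u-v)+2(|u|^2-|v|^2)v .
\]
The potential $2|u|^2$ is real, so it does not contribute to the growth of the
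$L^2$-norm. By \eqref{eq:density},
\[
 \|u(t)-v(t)\|_{L^2}\le\|q-p\|_{L^2}
 +2\|p\|_{L^2}\int_0^t\bigl\||u|^2-|v|^2\bigr\|_{C^0}\dd s\lesssim\delta^{1/6}.
\]
The claim follows from $\|f\|_{C^0}^2\le2\|f\|_{L^2}\|f'\|_{L^2}$ and \eqref{eq:mu}.
\end{proof}

Locality now removes the assumption on the supports.

\begin{thm}\label{thm:stability}
There is an absolute constant $\alpha>0$ with the following property. For every $m$
there are $C,K,N$ such that, for all $R\ge1$, $|t|\le R$ and $q,p\in C_b^\infty$ with
$\|q\|_{C^K},\|p\|_{C^K}\le R$,
\[
 \|S_tq-S_tp\|_{C^m}\le CR^N\|q-p\|_{C^0}^{\alpha}.
\]
\end{thm}

\begin{proof}
By \eqref{eq:growth} we may assume $0<\delta:=\|q-p\|_{C^0}\le1$. Let $L\ge L_1:=CR^{200}$,
with $C$ and $K$ large. For $y\in\R$, the functions $q^{L,y}$ and $p^{L,y}$ satisfy the
hypotheses of Prop.~\ref{prop:compact} with $4L$ in place of $R$. By \eqref{eq:cut},
\[
 |S_tq(y)-S_tp(y)|\le4/L+CL^{N_0}\delta^{1/12}.
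\]
Choose $L:=\max(L_1,\delta^{-2\alpha})$ with $2\alpha:=1/(12N_0+12)$. This gives the
estimate for $m=0$ with exponent $2\alpha$. The general case follows from
\eqref{eq:LK} and \eqref{eq:growth}.
\end{proof}

Representatives of generalized solutions satisfy the equation only approximately.
We therefore need the following version.

\begin{cor}\label{cor:approx}
There are absolute constants $C,K,N$ with the following property. Let $R\ge1$ and
$T\le R$. Let $v$ be admissible on $[-T,T]\times\R$, and suppose that
$\|v(t)\|_{C^K}\le R$ and
$\|(i\partial_tv+\partial_x^2v-2|v|^2v)(t)\|_{C^2}\le\delta$ for all $t$. Then
\[
 \|v(t)-S_tv(0)\|_{C^0}\le CR^N\delta^\alpha\qquad(|t|\le T).
\]
\end{cor}

\begin{proof}
Let $t>0$, and let $K_0\ge2$ be an index $K$ that works in Thm.~\ref{thm:stability} for
$m=0$. By \eqref{eq:growth}, if $K$ is large, there is $B\ge R$, at most polynomial in
$R$, such that $\|S_sv(t')\|_{C^{K_0}}\le B$ for $0\le s,t'\le t$. Divide $[0,t]$ into
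$\lceil tB^2\rceil$ intervals $[t_j,t_{j+1}]$ of equal length $h\le B^{-2}$.
Lemma~\ref{lem:short} gives $\|v(t_{j+1})-S_hv(t_j)\|_{C^0}\le C\delta$. Apply
Thm.~\ref{thm:stability} to each term of
\[
 v(t)-S_tv(0)=\sum_j\bigl(S_{t-t_{j+1}}v(t_{j+1})-S_{t-t_{j+1}}S_hv(t_j)\bigr).\qedhere
\]
\end{proof}

\begin{rem}\
\begin{enumerate}
\item Apply Thm.~\ref{thm:stability} to $q$ and its translates. It follows that every
 almost periodic $q\in C_b^\infty$ has a global solution which is almost periodic in
 $x$ at every time. In particular, quasi-periodic data with absolutely and rapidly
 convergent Fourier series have global solutions, without any smallness or
 arithmetic condition.
\item Consider the semiclassical equation
 $i\hbar\partial_tu=-\hbar^2\partial_x^2u+2|u|^2u$, with data whose $C^m$-norms are
 polynomial in $1/\hbar$. By scaling, perturbations of order $O(\hbar^\infty)$ in
 every $C^m$ remain of that order for all times polynomial in $1/\hbar$. This
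 includes times after the formation of dispersive shocks.
\end{enumerate}
\end{rem}

\section{\label{sec6}Well-posedness in the sharp topology}

Polynomial bounds preserve moderateness, and H\"older estimates with polynomial
constants preserve negligibility. Our main result is therefore a consequence of
the preceding sections.

\begin{thm}\label{thm:sharp}
Let $u_0\in\Gb(\R)$.
\begin{enumerate}
\item For every positive invertible $T\in\Rtil$, finite or infinite, there is exactly
 one $u\in\Gb([-T,T]\times\R)$ which satisfies \eqref{eq:NLS} and $u(0)=u_0$.
\item The maps $u_0\mapsto u(t)$, $t\in\Rtil$, form a group of homeomorphisms of
 $\Gb(\R)$ for the sharp topology. For every $m$ there are $C,K,N$ such that
 \eqref{eq:main} holds for all $u_0,v_0\in\Gb(\R)$ and $t\in\Rtil$.
\end{enumerate}
In particular, every compactly supported GSF is the initial value of a solution
which is a GSF on all of $\Rtil^2$.
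\end{thm}

\begin{proof}
(i): Let $u_0=[u_{0\eps}]$ and $u_\eps(t):=S_tu_{0\eps}$. By \eqref{eq:growth} and the
equation, every derivative of $u_\eps$ has a moderate sup-norm on
$[-T_\eps,T_\eps]\times\R$. So $u:=[u_\eps]$ is a solution.

Let $[v_\eps]$ be any solution with initial value $u_0$. Then the residuals
$i\partial_tv_\eps+\partial_x^2v_\eps-2|v_\eps|^2v_\eps$ and the differences
$v_\eps(0)-u_{0\eps}$ are negligible with all their derivatives. Apply
Cor.~\ref{cor:approx} and Thm.~\ref{thm:stability} with a moderate $R=R_\eps$ and a
negligible $\delta=\delta_\eps$. They show that $\sup|v_\eps-u_\eps|$ is negligible. By
\eqref{eq:LK} the same holds for all $x$-derivatives, and then, by the equation, for
all derivatives. Hence $[v_\eps]=u$.

(ii): For $t=[t_\eps]$ we have $u(t)=[S_{t_\eps}u_{0\eps}]$. This is independent of the
representative of $u_0$ by Thm.~\ref{thm:stability}. It is independent of the
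representative of $t$ because $\partial_tu_\eps$ is moderate. The group law and
\eqref{eq:main} hold for each $\eps$, and so pass to the quotient. If
$\|u_0-v_0\|_K\le[\eps^s]$ with $s>0$, then \eqref{eq:main} bounds $\|u(t)-v(t)\|_m$ by
$[\eps^{\alpha s}]$ times a generalized number that depends neither on $s$ nor on
$v_0$. This proves sharp continuity, and the inverse map is the one for $-t$.

Finally, all derivatives of $u_\eps$ are moderate at every point of $\Rtil^2$. So
$(u_\eps)$ defines a GSF there.
\end{proof}

The theorem does not extend to the other sign of the nonlinearity.

\begin{example}\label{exa:focusing}
The focusing equation $i\partial_tu=-\partial_x^2u-2|u|^2u$ has the solutions
$A_0(t,x)=-ie^{2it}$ and
\[
 A(t,x)=e^{2it}\,\frac{\cos(\sqrt2x)+i\sqrt2\sinh2t}{\sqrt2\cosh2t-\cos(\sqrt2x)}
\]
(see \cite{AEK}). All their derivatives are bounded on $\R^2$, and each derivative of
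$A-A_0$ is $O(e^{2t})$ as $t\to-\infty$. For real $0<t_0<T$, the nets
\[
 \eps^{-1}A\bigl((t-t_0)/\eps^2,x/\eps\bigr)\qquad\text{and}\qquad
 \eps^{-1}A_0\bigl((t-t_0)/\eps^2,x/\eps\bigr)
\]
define two solutions in $\Gb([-T,T]\times\R)$. They have the same initial value, which
is a generalized constant, but they differ at $(t_0,0)$.
\end{example}

\begin{rem}
Dispersive equations are often posed in the algebra defined by the norms of $H^m$
instead of $C^m$ \cite{BO,Bu,Me}. Existence there follows from the conservation laws,
and Thm.~\ref{thm:sharp} gives uniqueness as well. Indeed, the difference $e_\eps$ of
representatives $u_\eps,v_\eps$ of two solutions is negligible in $C^0$. If $f_\eps$ is
the difference of their residuals, then
\[
 \frac{\mathrm d}{\mathrm dt}\|e_\eps\|_{L^2}\le
 C\|e_\eps\|_{C^0}\bigl(\|u_\eps\|_{L^4}^2+\|v_\eps\|_{L^4}^2\bigr)+\|f_\eps\|_{L^2}.
\]
So $e_\eps$ is negligible in $L^2$, and by interpolation in every $H^m$.
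\end{rem}

\section{Conclusions and further developments}

The generalized norms of \cite{GK} support a global existence, uniqueness and
continuity theorem for a nonlinear equation without dissipation, with no growth
condition beyond moderateness. For \eqref{eq:NLS} the logarithmic conditions are an
artifact of Gronwall's inequality. For the focusing equation some restriction is
needed.

We have not tried to optimize the exponents, and we do not know whether
\eqref{eq:main} holds with $\alpha=1$. The loss comes from balancing the error in
\eqref{eq:approx} against the constant in Prop.~\ref{prop:key}, where the oscillation
of $Q$ was ignored. We also do not know whether the $C^m$-norms in
Thm.~\ref{thm:global} can actually be unbounded in time.

Our proofs use integrability throughout. It remains open whether a defocusing
Schr\"odinger equation with a higher power, or the cubic equation in higher
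dimensions, can be well posed in the sharp topology.

\end{document}
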